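\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
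\newcommand{\fin}{\mathrm{fin}}
\newcommand{\av}{\mathrm{av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The fourth moment at a fixed point]{The fourth moment of Hecke--Maass forms at a fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the asymptotic formula
\[
\frac{1}{\#\{\varphi : |t_\varphi|\le T\}}\sum_{|t_\varphi|\le T}\varphi(z)^4=3+O(T^{-\delta}),
\]
where $\varphi$ runs over the normalized Hecke--Maass cusp forms on the modular surface, or on a compact arithmetic surface attached to a maximal order. The point $z$ is fixed and satisfies an explicit Diophantine condition. On the modular surface, this condition holds for almost every point and for every algebraic point lying on no rational geodesic. The constant $3$ is the one predicted by the random wave model, and we obtain more generally Wick's formula for four points near $z$.

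The proof combines the theta correspondence with effective equidistribution in the space of three-dimensional lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Overview}
High-energy eigenfunctions on a surface with chaotic geodesic flow are expected to take Gaussian values \cite{Berry,HR}. One can test this by fixing the eigenfunction and choosing the point at random, or by fixing the point and choosing the eigenfunction at random. In the second form, the prediction is known in physics as the Porter--Thomas law \cite{PT}. The local Weyl law confirms its second moment. The fourth moment is not linear in the spectral projectors, and on arithmetic surfaces it depends on the Diophantine nature of the point. We evaluate it here, with a power saving, at all points satisfying an explicit Diophantine condition.

\subsection{Context}
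Let $B$ be an indefinite quaternion algebra over $\Q$ of reduced discriminant $D\ge1$, and let $R\subset B$ be a maximal order. Fix an identification $B\otimes\R=M_2(\R)$, and let $\Gamma$ be the group of elements of norm one in $R$. When $D=1$ we take $R=M_2(\Z)$, so that $\Gamma\backslash\HH$ is the modular surface. Otherwise $\Gamma\backslash\HH$ is compact. In both cases its area is $A=\frac\pi3\prod_{p\mid D}(p-1)$.

Let $\cF$ be a basis of real-valued Hecke--Maass cusp forms on $\Gamma\backslash\HH$, orthonormal for the invariant probability measure. In the compact case, a cusp form means a form of mean zero. We write $1/4+t_\varphi^2$ and $\lambda_\varphi(n)$ for the Laplace and normalized Hecke eigenvalues of $\varphi$. The set $\cF(T):=\{\varphi\in\cF:|t_\varphi|\le T\}$ has $AT^2/4\pi+O(T\log T)$ elements. We study
\[
M(z,T):=\frac1{\#\cF(T)}\sum_{\varphi\in\cF(T)}\varphi(z)^4 .
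\]

The fourth moment over the surface is now well understood. For the modular group, the asymptotic $\int\varphi^4\to3$ was proved by Buttcane--Khan \cite{BK} under the Lindel\"of hypothesis, and unconditionally in a recent preprint of Zhu \cite{Zhu}, following an upper bound of Ki \cite{Ki}. Such results carry no information about a prescribed point.

At a prescribed point, the local Weyl law and the Iwaniec--Sarnak bound $\varphi(z)\ll T^{5/12+\eps}$ \cite{IS} give $M(z,T)\ll T^{5/6+\eps}$. Chamizo \cite{Chamizo} conjectured, for the groups $\Gamma_0(q)$, that $M(z,T)\ll T^\eps$. Assing--Humphries \cite{AH} recently proved this bound at Heegner points, using Waldspurger's formula and the spectral large sieve. Theta functions have yielded sharp upper bounds for the analogous moments in the weight and level aspects \cite{KS,KNS}. In the spectral aspect, Steiner reduced Chamizo's conjecture to a matrix counting problem; see \cite[\S1.1]{AH}. We know of no previous asymptotic formula for $M(z,T)$ at any point without complex multiplication.

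\subsection{Main result}
Let $B^0$ denote the space of traceless elements of $B$. For $z\in\HH$ and traceless $\beta=\left(\begin{smallmatrix}p&q\\r&-p\end{smallmatrix}\right)$, set
\[
\ell_z(\beta):=\frac{r|z|^2-2p\Re z-q}{\Im z}.
\]
The nonempty sets $\{z:\ell_z(\beta)=0\}$ with $0\neq\beta\in B^0$ are the \emph{rational geodesics}. We call $z$ \emph{Diophantine} if
\begin{equation}\label{eq:dioph}
|\ell_z(\beta)|\gg_z\|\beta\|^{-3}\qquad\text{for all nonzero }\beta\in R\cap B^0 .
\end{equation}
Almost every point is Diophantine, by the Borel--Cantelli lemma. On the modular surface, Schmidt's theorem \cite{Schmidt} shows that $z$ is Diophantine whenever $1$, $\Re z$ and $|z|^2$ are algebraic and linearly independent over $\Q$. An example is $z=2^{1/3}+i$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for every Diophantine point $z$,
\[
M(z,T)=3+O_{R,z}(T^{-\delta}).
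\]
\end{theorem}

The mean of $\varphi(z)^2$ over $\cF(T)$ tends to $1$, so the Paley--Zygmund inequality shows that a positive proportion of forms have the expected size at $z$:

\begin{theorem}
Let $z$ be Diophantine and let $0\le\kappa<1$. The proportion of $\varphi\in\cF(T)$ with $\varphi(z)^2>\kappa$ is at least $(1-\kappa)^2/3-o(1)$ as $T\to\infty$.
\end{theorem}

\begin{remark*}
Some hypothesis on $z$ is necessary. Take $D=1$ and $z=i$, and let $p\equiv1\pmod 4$ be prime. By the local Weyl law, the mean of $\lambda_\varphi(p)\varphi(i)^2$ tends to $4p^{-1/2}$. As $p$ varies, the $\lambda_\varphi(p)$ are asymptotically orthogonal, with mean square $1+1/p$ \cite{Sarnak87}. Bessel's inequality then gives $M(i,T)\to\infty$.
\end{remark*}

\subsection{Four-point correlations}
Let $d$ denote hyperbolic distance, and put
\[
P_t(z_1,z_2):=P_{-1/2+it}(\cosh d(z_1,z_2)),\qquad d\nu(t):=\tfrac1{2\pi}t\tanh(\pi t)\,dt .
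\]
The Gaussian random wave with parameter $t$ has covariance $P_t$. By Wick's formula, its four-point function is
\[
\cW(t):=P_t(z_1,z_2)P_t(z_3,z_4)+P_t(z_1,z_3)P_t(z_2,z_4)+P_t(z_1,z_4)P_t(z_2,z_3).
\]
Theorem \ref{thm:main} is the case $z_1=\dots=z_4=z$ of the following result, in which the points may be many wavelengths apart.

\begin{theorem}\label{thm:wick}
There is an absolute constant $\delta>0$ with the following property. Let $z$ be Diophantine, let $T\ge1$, and let $z_1,\dots,z_4$ lie within distance $T^{-1+\delta}$ of $z$. Then
\[
\sum_{\varphi\in\cF(T)}\varphi(z_1)\varphi(z_2)\varphi(z_3)\varphi(z_4)=A\int_0^T\cW(t)\,d\nu(t)+O_{R,z}(T^{2-\delta}).
\]
\end{theorem}

\subsection{Method}
The theta kernel of $R$, evaluated at $(z,z)$, is an automorphic function $\Theta$ on $\SL_2$ with spectral coefficients $\varphi(z)^2$. Thus $\|\Theta\|^2$ is a weighted fourth moment, as in \cite{KS,KNS}. To evaluate it, we use two devices of Nelson. The splitting $B=\Q\oplus B^0$ separates a Jacobi theta function from the kernel \cite{NelsonSym}, and the squared modulus of that function can be unfolded \cite{NelsonTheta}.

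What remains is a count of orthogonal pairs of integer vectors in a slab of dimensions $1\times T\times T$. In the manner of \cite{EMM,Marklof}, we write this count as an average along an expanding unipotent curve. Our curve lies in $\SL_3(\R)/\SL_3(\Z)$, where it equidistributes at a polynomial rate by a theorem of Yang \cite{Yang}. We may therefore replace $|\Theta|^2$ by an average over $\SL_3$. That average can be integrated exactly, and it produces the three pairings in $\cW$. The exponent $\delta$ depends on Yang's, and we have not computed it.

\section{Division of the proof}\label{sec:division}
Here we deduce Theorem \ref{thm:wick} from five statements, which are proved in \S\S\ref{sec:spectral}--\ref{sec:weights}.

\subsection{Conventions}
We fix a Diophantine point $z$ and a small $\delta>0$. We take $T$ large, put $U:=T^\delta$, and assume that $d(z_i,z)\le U/T$. The letters $c$ and $C$ denote small and large positive absolute constants. They may change from line to line, but do not depend on $\delta$. Implied constants may depend on $R,z,\delta,\eps$.

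We write $e$ for the standard character of $\A/\Q$, with $e(x)=e^{2\pi ix}$ on $\R$. Adelic vector spaces carry the Haar measure for which the rational points have covolume one. Let $G:=\SL_2$, let $P$ be its upper triangular subgroup, and give $[G]:=G(\Q)\backslash G(\A)$ the invariant probability measure. Put
\[
n(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad [r]:=\begin{pmatrix}r&0\\0&1/r\end{pmatrix},\qquad a(y):=[y^{1/2}]\in G(\R).
\]
The main involution of $B$ is denoted by $\iota$.

\subsection{The test function}\label{sec:test}
Let $V$ be a smooth even real function, supported in $1/4\le|x|\le2$, with $V^{(j)}\ll_jU^j$. Fix an even real Schwartz function $\varrho$ such that $\int\varrho(x)e^{ix\xi}dx$ vanishes for $|\xi|\ge1$ and equals $1$ near $\xi=0$. Define
\[
h(t):=(t^2+\tfrac14)\int_\R\frac{V(x)}{T^2x^2+1/4}\,U^2\varrho\big(U^2(t/T-x)\big)\,dx .
\]
Then $h$ is even and entire, of exponential type at most $U^2/T$, and $h(i/2)=0$. All moments of $\varrho$ of positive order vanish, so Taylor's theorem gives
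\begin{equation}\label{eq:hV}
h(t)=V(t/T)+O_j\big((T+|t|)^{-j}\big)
\end{equation}
for real $t$ and every $j$. For imaginary $t$ with $|t|\le1/2$, this holds with $V(t/T)$ read as $0$. Let $k$ be the point-pair invariant with Selberg transform $h$. It is smooth, and vanishes at distances greater than $U^2/T$.

\subsection{Theta functions}\label{sec:theta}
Fix a real $\psi\in C_c^\infty((1,2))$ with $\int\psi(y)^2y\,dy=1$, and set
\[
\Psi_{ij}(\gamma):=\psi(\det\gamma)\,k(\gamma z_j,z_i)\qquad(\gamma\in M_2(\R)).
\]
Let $\alpha\in B$ have norm $1$ and \emph{denominator} $m$, meaning that $m\alpha$ is a primitive element of $R$. Necessarily $(m,D)=1$. Define even Schwartz functions on $B(\A)$ by
\[
\Phi_1:=\Psi_{12}\otimes1_{\alpha^{-1}\widehat R},\qquad\Phi_2:=\Psi_{34}\otimes1_{\widehat R}.
\]
Let $\omega$ denote the Weil representation of $G(\A)$ attached to $(B,\nr)$, and put
\[
\Theta_i(g):=\sum_{\gamma\in B}\omega(g)\Phi_i(\gamma).
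\]
These functions on $[G]$ decay rapidly in the cusp (\S\ref{sec:weil}).

\subsection{The spectral side}
Let a superscript $D$ indicate omission of the Euler factors at $p\mid D$, and put $L_\varphi:=L^D(1,\ad\varphi)/\zeta^D(2)^2>0$. We show in \S\ref{sec:spectral} that
\begin{equation}\label{eq:spectral}
\langle\Theta_1,\Theta_2\rangle=\frac{2\pi}{DA}\sum_{\varphi\in\cF}L_\varphi h(t_\varphi)^2\varphi(\alpha z_1)\varphi(z_2)\varphi(z_3)\varphi(z_4)+O(m^2T^{7/4+\eps}).
\end{equation}

\subsection{Doubling and averaging}
Let $W_d$ be the space $\Q^d\oplus\Q^d$ with the quadratic form $u\cdot v$. For $\gamma_1,\gamma_2\in B$, write
\[
\gamma_1+\gamma_2=u_0+u,\qquad\gamma_1-\gamma_2=v_0+v,\qquad u_0,v_0\in\Q,\quad u,v\in B^0 .
\]
Then $\nr\gamma_1-\nr\gamma_2=u_0v_0+\frac12\tr(uv^\iota)$. We express $u$ in a fixed basis of $B^0$ and $v$ in the dual basis. This identifies $B\oplus B$ with $W_1\oplus W_3$. With $f:=\Phi_1\otimes\overline{\Phi_2}$, we have
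\[
\Theta_1(g)\overline{\Theta_2(g)}=\theta(g;f),
\]
where $\theta(g;f)$ denotes the sum of $\omega(g)f$ over all rational vectors.

The group $\SL_3$ acts on $W_3$ by the isometries $\sg(u,v):=(\sg u,{}^t\sg^{-1}v)$, and we let it act trivially on $W_1$. Using the probability measure, define
\[
\theta^\av(g;f):=\int_{\SL_3(\A)/\SL_3(\Q)}\theta(g;f\circ\sg)\,d\sg .
\]
We prove in \S\ref{sec:main} the exact formula
\begin{equation}\label{eq:main}
\int_{[G]}\theta^\av(g;f)\,dg=\frac{2\pi}{Dm^2}\int_0^\infty h(t)^2\cW(t)\,d\nu(t).
\end{equation}

\subsection{The counting problem}\label{sec:count-statement}
The space $B^0\otimes\R$ is the orthogonal sum of a line and the plane $\ker\ell_z$. Choose $\sg_z\in\SL_3(\R)$ carrying these subspaces, in the $u$-coordinates, to $\R\times0$ and $0\times\R^2$. Then ${}^t\sg_z^{-1}$ does the same in the $v$-coordinates. For $\bx=(u,v)\in W_3(\R)$, we write
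\begin{equation}\label{eq:primes}
\sg_zu=(u',u''),\qquad{}^t\sg_z^{-1}v=(v',v''),\qquad u',v'\in\R,\quad u'',v''\in\R^2,
\end{equation}
and put $\bx':=(u',v')$ and $\bx'':=(u'',v'')$.

For a Schwartz function $f_0$ on $W_3(\A)$, define the discrepancy
\[
\cD(f_0):=\sum_{\bx}f_0(\bx)-\int_{\SL_3(\A)/\SL_3(\Q)}\sum_{\bx}f_0(\sg\bx)\,d\sg,
\]
where both sums are over $\bx=(u,v)\in W_3$ with $u\cdot v=0$. It depends only on the restriction of $f_0$ to the cone $u\cdot v=0$.

A function on $\A_\fin^n$ has \emph{level $N$} if it is supported on $N^{-1}\widehat\Z^n$ and invariant under $N\widehat\Z^n$. For a Schwartz function $F$ on $\R^2\times\R^4$, let $\|F\|_j$ be the supremum of $(1+|x|)^{20}|\partial F(x)|$ over all $x$ and all partial derivatives $\partial$ of order at most $j$. The following is proved in \S\ref{sec:count}.

\begin{proposition*}
Let $X,Y>0$, and let $f_0=F(\bx'/X,\bx''/Y)\otimes f_\fin$, where $f_\fin$ has level $N$ and $|f_\fin|\le1$. Then
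\begin{equation}\label{eq:count-a}
\cD(f_0)\ll N^C\|F\|_0\,(X^{2/3}+X^{12})\,Y^2 .
\end{equation}
If $Y\ge1$, then also
\begin{equation}\label{eq:count-b}
\cD(f_0)\ll N^C\|F\|_C\,(X+X^{-1})^C\,Y^{2-c}.
\end{equation}
\end{proposition*}

\subsection{The error term}
We deduce from this proposition in \S\ref{sec:error} that
\begin{equation}\label{eq:error}
\int_{[G]}\big(\theta(g;f)-\theta^\av(g;f)\big)\,dg\ll(mU)^CT^{2-c}.
\end{equation}

\subsection{Completion of the proof}
Put $I:=A\int_0^\infty V(t/T)^2\cW(t)\,d\nu(t)$. Together, \eqref{eq:hV}, \eqref{eq:spectral}, \eqref{eq:main} and \eqref{eq:error} give
\begin{equation}\label{eq:weighted}
\sum_\varphi L_\varphi V(t_\varphi/T)^2\varphi(\alpha z_1)\varphi(z_2)\varphi(z_3)\varphi(z_4)=\frac I{m^2}+O\big((mU)^CT^{2-c}\big).
\end{equation}
In \S\ref{sec:weights} we use the freedom in $\alpha$ to remove the weights, obtaining
\begin{equation}\label{eq:unweighted}
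\sum_\varphi V(t_\varphi/T)^2\prod_{i=1}^4\varphi(z_i)=I+O(U^CT^{2-c}).
\end{equation}
Choose $\delta$ so small that this error is $O(T^2/U)$.

First let $V|_{x>0}$ equal $1$ within $1/U$ of $\{1/2,1\}$ and be supported within $2/U$ of that set. Apply \eqref{eq:unweighted} with all four points equal to $z_i$. We find that the sum of $\varphi(z_i)^4$, over $t_\varphi$ within $T/U$ of $T/2$ or $T$, is $O(T^2/U)$.

Next take $0\le V\le1$, with $V|_{x>0}$ equal to $1$ on $[1/2,1]$ and supported within $1/U$ of that interval. By H\"older's inequality and the bound $|\cW|\le3$,
\[
\sum_{T/2<t_\varphi\le T}\ \prod_{i=1}^4\varphi(z_i)=A\int_{T/2}^T\cW\,d\nu+O(T^{2-\delta}).
\]
The hypothesis on the $z_i$ persists when $T$ is decreased. Summing over $T,T/2,T/4,\dots$ proves Theorem \ref{thm:wick}.

\section{Preliminaries}

\subsection{Point-pair invariants}\label{sec:ppi}
We refer to \cite{Iwaniec} for background. Let $\mu$ denote hyperbolic area. We have $k=\int_0^\infty h(t)P_t\,d\nu(t)$ and $\int_\HH k(\cdot,z)\,d\mu=h(i/2)$. Convolution of point-pair invariants multiplies their transforms. Averaging one argument of $k$ over circles of radius $d(z_i,z_j)$ produces a point-pair invariant $k_{ij}$ with transform $h(t)P_t(z_i,z_j)$.

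In the disc model centered at $z$, an element $\gamma\in M_2(\R)$ becomes $\left(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\right)$, with $\det\gamma=|a|^2-|b|^2$. The plane $a=0$ is $\ker\ell_z$. For $\det\gamma>0$, we have
\[
\sinh^2\tfrac12d(\gamma z,z)=|b|^2/\det\gamma .
\]
Write $\gamma=y^{1/2}g$ with $g\in G(\R)$, and put $\rho:=|a(g)|$. Lebesgue measure in the matrix entries is then $y\,dy\,dg$, where
\begin{equation}\label{eq:measure}
dg=2\rho\,d\rho\,d(\arg a)\,d(\arg b).
\end{equation}
The pushforward of $dg$ under any orbit map $G(\R)\to\HH$ is $\pi\mu$.

\begin{lemma*}
We have $\Psi_{ij}(\gamma)=T^2F(a,Tb)$, where each Schwartz seminorm of $F$ is $\ll U^{O(1)}$. The exponent depends only on the seminorm.
\end{lemma*}
\begin{proof}
As a function of $x=\sinh^2(d/2)$, the kernel $P_t$ equals ${}_2F_1(\frac12+it,\frac12-it;1;-x)$. Its $l$th derivative is a constant of size $O((1+|t|)^{2l})$ times
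\[
{}_2F_1(l+\tfrac12+it,\,l+\tfrac12-it;\,l+1;\,-x).
\]
This is a spherical function on hyperbolic space of dimension $2l+2$, so it is bounded by $1$. Hence $k=T^2k_0(T^2x)$, where $k_0^{(l)}\ll_l1$ and $k_0$ is supported in $[0,U^4]$.

Write $z_i=g_iz$ with $g_i=1+O(U/T)$. Then $T\,b(g_i^{-1}\gamma g_j)$ is a real-linear function of $(a,Tb)$ with coefficients $O(U)$. On the support of $\Psi_{ij}$ we have $\det\gamma\asymp1$, $a\ll1$ and $Tb\ll U^2$. The claim follows from the chain rule.
\end{proof}

\subsection{Weil representations}\label{sec:weil}
We recall some formulas from \cite{Weil64}. On $B$, locally and globally,
\[
\omega(n(x))\Phi(\gamma)=e(x\nr\gamma)\Phi(\gamma),\qquad\omega([r])\Phi(\gamma)=|r|^2\Phi(r\gamma).
\]
On even functions, $\sigma_0:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ acts, up to sign, by the Fourier transform for the pairing $e(\tr(\gamma_1\gamma_2^\iota))$. The self-dual measure is Lebesgue measure on $M_2(\R)$, and it gives $R_p$ the volume $|D|_p$.

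Since $h(i/2)=0$, we have $\int\Psi_{ij}(\gamma)e(x\det\gamma)\,d\gamma=0$ for all $x$. So $\omega(g)\Psi_{ij}(0)$ vanishes on the open Bruhat cell, hence everywhere, and
\begin{equation}\label{eq:zero}
\omega(g)\Phi_i(0)=0\qquad(g\in G(\A)).
\end{equation}
It follows that $\Theta_i$ decays rapidly on Siegel sets.

For a Schwartz function $f_0$ on $W_d(\A)$, put $\widetilde f_0(u,\xi):=\int f_0(u,v)e(\xi\cdot v)\,dv$, and view $(u,\xi)$ as a $d\times2$ matrix $M$. Then $(\omega(g)f_0)^\sim(M)=\widetilde f_0(Mg)$. By Poisson summation,
\begin{equation}\label{eq:poisson}
\theta(g;f_0)=\sum_{M\in M_{d\times2}(\Q)}\widetilde f_0(Mg).
\end{equation}
At the finite places, partial Fourier transforms and the operators $\omega(g)$ with $g\in G(\widehat\Z)$ preserve functions of level $N$. They increase supremum norms by at most $N^C$.

\subsection{Mean values}\label{sec:mean}
We use Siegel's mean value theorem \cite{Siegel,Weil65} in the following form. If $l<d$, then the average over $\SL_d(\A)/\SL_d(\Q)$ of the sum of a function over the rational $d\times l$ matrices of rank $l$ equals its integral over $M_{d\times l}(\A)$. For $f_1$ on $W_1(\A)$, this and \eqref{eq:poisson} give
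\begin{equation}\label{eq:meanW1}
\int_{[G]}\theta(g;f_1)\,dg=\int_\A f_1(u_0,0)\,du_0+\int_\A f_1(0,v_0)\,dv_0 .
\end{equation}

\begin{lemma*}
For a Schwartz function $f_0$ on $W_3(\A)$,
\[
\theta^\av(g;f_0)=\int_{\A^3}f_0(u,0)\,du+\int_{\A^3}f_0(0,v)\,dv+\sum_{\sigma\in P(\Q)\backslash G(\Q)}\omega(\sigma g)f_0(0).
\]
The difference $\Xi(g;f_0):=\theta(g;f_0)-\theta^\av(g;f_0)$ is bounded on $[G]$ by a continuous seminorm of $f_0$, and
\begin{equation}\label{eq:constant-term}
\int_{\A/\Q}\Xi(n(x)g;f_0)\,dx=\cD(\omega(g)f_0).
\end{equation}
\end{lemma*}
\begin{proof}
In \eqref{eq:poisson}, the group $\SL_3$ acts on $M$ by left multiplication. The matrices of rank $2$ and of rank $0$ give the first and second terms. Those of rank $1$ are the matrices $(0,\xi)\sigma$ with $0\ne\xi\in\Q^3$, and they give the third term. This term is a convergent Eisenstein series, because $\omega(a(y))$ multiplies the value at $0$ by $y^{3/2}$.

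On a Siegel set, both $\theta$ and $\theta^\av$ equal $\omega(g)f_0(0)+O(1)$, so $\Xi$ is bounded. Finally, integration over $x$ selects the vectors with $u\cdot v=0$.
\end{proof}

\subsection{Diophantine estimates}\label{sec:dioph}
For nonzero $u,v\in\Z^3$, we have
\begin{equation}\label{eq:dioph2}
|u'|,\,|u''|\gg|u|^{-3},\qquad|v'|,\,|v''|\gg|v|^{-3}.
\end{equation}
The bounds for $u'$ and $v'$ restate \eqref{eq:dioph}. To bound $u''$, we may assume that $|u'|\asymp|u|$. Choose a nonzero $v\in\Z^3$ with $u\cdot v=0$ and $|v|\le|u|$. Then $|u'v'|=|u''\cdot v''|\ll|u''||u|$, so $|u''|\gg|v'|\gg|u|^{-3}$. The case of $v''$ is symmetric.

\subsection{Effective equidistribution}\label{sec:equi}
Let $\bX_N$ be the quotient of $\SL_3(\R)$, on the right, by the principal congruence subgroup of level $N$. We give it the invariant probability measure. Put $\sa(Y):=\diag(1,Y,Y^{-1})$ and $\sn(s):=1+sE_{23}$.

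Yang \cite[Theorem 1.3]{Yang} proves a dichotomy for each $x\in\bX_1$ and all large $Y$. The first alternative is that
\begin{equation}\label{eq:yang}
\int_{-1/2}^{1/2}\cG(\sa(Y)\sn(s)x)\,ds=\int_{\bX_1}\cG+O(Y^{-c}\|\cG\|_{\mathrm{Sob}})
\end{equation}
for all $\cG\in C_c^\infty(\bX_1)$, with a fixed Sobolev norm. The second supplies a nonzero vector of bounded length, in the lattice $x$ or its dual, whose last two coordinates are at most $Y^{-1/4}$ in absolute value.

Let $x$ be the class of $\sg_0\sg_z$, where $\sg_0$ is a fixed element of the lower right copy of $\SL_2(\R)$. By \eqref{eq:dioph2}, for large $Y$ there is no such vector even of length up to $Y^{1/13}$. So \eqref{eq:yang} holds for these $x$, and this is all that we use from \cite{Yang}.

We pass to $\bX_N$ by a van der Corput argument of Venkatesh \cite{Venkatesh}. Say that a smooth function on $\bX_N$ has \emph{complexity at most $H$} if it is supported over $\{\sg\SL_3(\Z):\|\sg\|\le H\}$ and its derivatives, up to a sufficiently large fixed order, are bounded by $H$.

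\begin{lemma*}
Let $\cG_s$, for $|s|\le1/2$, be a smooth family of functions on $\bX_N$ such that $\cG_s$ and $\partial_s\cG_s$ have complexity at most $H$. Let $x\in\bX_N$ be the class of $\sg_0\sg_z$. Then for $Y\ge1$,
\[
\int_{-1/2}^{1/2}\Big(\cG_s(\sa(Y)\sn(s)x)-\int_{\bX_N}\cG_s\Big)ds\ll(NH)^CY^{-c}.
\]
\end{lemma*}
\begin{proof}
Call the left side $\Delta$. Write $Y=Y_1Y_2$ with $Y_1,Y_2\ge1$, and put
\[
\mathcal A_s(\xi):=\int_0^1\cG_s(\sa(Y_1)\sn(r)\xi)\,dr-\int_{\bX_N}\cG_s\qquad(\xi\in\bX_N).
\]
Since $\sn(r)\sa(Y_2)=\sa(Y_2)\sn(r/Y_2^2)$, translating $s$ gives
\[
\Delta=\int_{-1/2}^{1/2}\mathcal A_s(\sa(Y_2)\sn(s)x)\,ds+O(HY_2^{-2}).
\]
Matrix coefficients of smooth vectors decay polynomially, uniformly over all unitary representations of $\SL_3(\R)$ without invariant vectors \cite{Oh}. Since $\sa(Y_1)\sn(r)=\sn(Y_1^2r)\sa(Y_1)$, it follows that $\mathcal A_s$ and $\partial_s\mathcal A_s$ have $L^2$-norm $O(HY_1^{-c})$.

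We have $\sup_s|\mathcal A_s|^2\ll\int(|\mathcal A_s|^2+|\partial_s\mathcal A_s|^2)\,ds$ pointwise. Let $\mathcal H$ be the function on $\bX_1$ obtained by summing the right side over the fibers of $\bX_N\to\bX_1$. Then $\mathcal H$ is a constant plus a function of complexity $O((NHY_1)^C)$, and $\int\mathcal H\ll N^9H^2Y_1^{-c}$. By Cauchy--Schwarz and \eqref{eq:yang},
\[
|\Delta|^2\ll N^9H^2Y_1^{-c}+(NHY_1)^CY_2^{-c}.
\]
Take $Y_1$ to be a small power of $Y$.
\end{proof}

\section{The spectral expansion}\label{sec:spectral}
In this section we prove \eqref{eq:spectral}. For real $x$ and $y>0$, the definitions give
\[
\Theta_1(n(x)a(y))=\frac2A\sum_{n\ge1}\frac{S_1(n)}{\sqrt n}\,ny\,\psi(ny)\,e(nx),
\]
where
\[
S_1(n):=\frac A{2\sqrt n}\sum_{\gamma\in R,\ \nr\gamma=n}k(\gamma z_2,\alpha z_1).
\]
By the pretrace formula and the vanishing of $h(i/2)$,
\[
S_1(n)=\sum_{\varphi\in\cF}h(t_\varphi)\lambda_\varphi(n)\varphi(\alpha z_1)\varphi(z_2)+\int_0^\infty b_1(t)\tau_t(n)\,dt .
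\]
Here $\tau_t(n):=\sum_{n_1n_2=n}(n_1/n_2)^{it}$. The function $b_1$ vanishes when $D>1$, while for $D=1$ it is
\[
b_1(t)=\frac A{2\pi}h(t)E(\alpha z_1,\tfrac12+it)\overline{E(z_2,\tfrac12+it)},
\]
with $E$ the Eisenstein series. Define $S_2$ and $b_2$ in the same way, with $(z_3,z_4)$ in place of $(\alpha z_1,z_2)$.

The $\Theta_i$ descend to bounded continuous functions on $\Gamma_0(D)\backslash G(\R)$. Long closed horocycles equidistribute in this space \cite{Sarnak81}, so the integral of $\Theta_1\overline{\Theta_2}(n(x)a(y))$ over $0\le x\le1$ tends to $\langle\Theta_1,\Theta_2\rangle$ as $y\to0$. Integrating against $(s-1)y^{s-2}dy$, we obtain
\begin{equation}\label{eq:abel}
\langle\Theta_1,\Theta_2\rangle=\frac4{A^2}\lim_{s\to1^+}(s-1)\sum_{n\ge1}\frac{S_1(n)\overline{S_2(n)}}{n^s}.
\end{equation}

By the Jacquet--Langlands correspondence, the elements of $\cF$ correspond to distinct newforms of level $D$. Rankin--Selberg theory therefore shows that the series
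\[
\sum_n\lambda_\varphi(n)\lambda_{\varphi'}(n)n^{-s}\quad(\varphi\ne\varphi'),\qquad\sum_n\lambda_\varphi(n)\tau_t(n)n^{-s}
\]
are regular at $s=1$. Since $\lambda_\varphi(p^j)^2=p^{-j}$ for $p\mid D$, it also gives
\[
\operatorname*{Res}_{s=1}\sum_n\frac{\lambda_\varphi(n)^2}{n^s}=\frac{L^D(1,\ad\varphi)}{\zeta^D(2)}\prod_{p\mid D}\frac{1-p^{-1}}{1-p^{-2}}=\frac{\pi A}{2D}L_\varphi .
\]
After multiplication by $s-1$, these series are bounded polynomially in the spectral parameters, uniformly for $1<s\le2$. As $h$ decays rapidly, we may take the limit termwise in every part of \eqref{eq:abel} that involves a cusp form. This gives the sum in \eqref{eq:spectral}.

It remains to bound the purely Eisenstein part when $D=1$. Put $\kappa(t):=t^{-1}+\log^2(2+t)$. For $t,t'>0$, Ramanujan's identity gives
\begin{align*}
\sum_n\frac{\tau_t(n)\tau_{t'}(n)}{n^s}&=\frac{|\zeta(s+it+it')|^2\,|\zeta(s+it-it')|^2}{\zeta(2s)}\\
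&\ll\kappa(t)\kappa(t')\Big(\frac1{(s-1)^2+(t-t')^2}+\log^2(2+|t-t'|)\Big).
\end{align*}
The functions $\kappa b_i$ are bounded and rapidly decreasing, because $E(\cdot,\frac12)=0$. The logarithmic term thus disappears in the limit \eqref{eq:abel}. By Young's inequality, the other term contributes $O(\|\kappa b_1\|_2\|\kappa b_2\|_2)$.

The point $\alpha z_1$ has height $O(m^2)$ in the standard fundamental domain. Hence $E(\alpha z_1,\frac12+it)\ll m(1+t)^{3/8+\eps}$, by \cite[Theorem 1.1]{HX}. By \cite[Theorem 1]{KKL}, we have $\int_0^Z|E(z_2,\frac12+it)|^2dt\ll Z^{1+\eps}$ for $Z\ge1$, uniformly for $z_2$ in a compact set. Therefore $\|\kappa b_1\|_2^2\ll m^2T^{7/4+\eps}$, and likewise for $b_2$. This proves \eqref{eq:spectral}.

\section{The main term}\label{sec:main}
In this section we prove \eqref{eq:main}.

\subsection{Reduction to local integrals}
Put
\[
f^+(u_0,v_0):=\int_{\A^3}f(u_0,v_0;u,0)\,du,\qquad f^-(u_0,v_0):=\int_{\A^3}f(u_0,v_0;0,v)\,dv .
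\]
Apply the lemma of \S\ref{sec:mean} in the variables $(u,v)$, and use the automorphy of theta functions on $W_1$. The condition $u=v=0$ means that $\gamma_1$ and $\gamma_2$ are scalars. Hence
\begin{multline*}
\theta^\av(g;f)=\theta(g;f^+)+\theta(g;f^-)\\
+\sum_{\sigma\in P(\Q)\backslash G(\Q)}\ \sum_{r_1,r_2\in\Q}\omega(\sigma g)\Phi_1(r_1)\overline{\omega(\sigma g)\Phi_2(r_2)} .
\end{multline*}

By \eqref{eq:meanW1}, the first two terms integrate to the sum of the integrals of $f$ over the four subspaces $\gamma_2=\pm\gamma_1$ and $\gamma_2=\pm\gamma_1^\iota$.

In the third term, $r_1r_2\ne0$ by \eqref{eq:zero}. We unfold the sum over $\sigma$. Integration over the unipotent radical of $P$ then forces $r_2=\pm r_1$. Since $\omega(g)\Phi_i(r)=\omega([r]g)\Phi_i(1)$ for $r\in\Q^\times$, we may unfold the sum over $r_1$ as well. Altogether,
\begin{equation}\label{eq:three}
\int_{[G]}\theta^\av(g;f)\,dg=2\big(\langle\Phi_1,\Phi_2\rangle+\langle\Phi_1,\Phi_2\circ\iota\rangle+J\big).
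\end{equation}
Here the inner products are those of $L^2(B(\A))$, and
\[
J:=\int_{\A^2}\omega(g_w)\Phi_1(1)\overline{\omega(g_w)\Phi_2(1)}\,dw,
\]
where $g_w\in G(\A)$ has bottom row $w$. Siegel's theorem fixes the normalization of $dw$. The calculations below also show that each function $w\mapsto\omega(g_w)\Phi_i(1)$ is square-integrable, which justifies the unfolding. Each of the three quantities in \eqref{eq:three} is a product of local integrals.

\subsection{Finite places}
We claim that all three local integrals at $p$ equal $|Dm^2|_p$. The first two equal the volume of $R_p\cap\alpha^{-1}R_p$. This lattice has index $|m|_p^{-2}$ in $R_p$, by the Cartan decomposition, so the claim holds for them.

For the third, write $g_w=[p^j]g_0$ with $g_0\in G(\Z_p)$. For given $j$, the corresponding set of $w$ has measure $p^{2j}(1-p^{-2})$.

If $p\nmid D$, both local Schwartz functions are invariant under $G(\Z_p)$, and $\alpha^{-1}R_p\cap\Q_p=m\Z_p$. Thus
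\[
J_p=\sum_{j\ge v_p(m)}p^{-4j}\,p^{2j}(1-p^{-2})=|m|_p^2 .
\]

If $p\mid D$, both functions equal $1_{R_p}$. This function is fixed by the Iwahori subgroup, which has index $p+1$ in $G(\Z_p)$. For the remaining $g_0$, the function $|\omega(g_0)1_{R_p}|$ is $p^{-1}$ times the indicator of the dual of $R_p$. That lattice meets $\Q_p$ in $\Z_p$. Thus $J_p=(1+p\cdot p^{-2})/(p+1)=p^{-1}$, as claimed.

\subsection{The real place}
Averaging on the right over the stabilizer of $z_2$ and using \S\ref{sec:ppi}, we get
\begin{align*}
\langle\Psi_{12},\Psi_{34}\rangle&=\int_{G(\R)}k(gz_2,z_1)\,k_{24}(gz_2,z_3)\,dg\\
&=\pi\int_0^\infty h(t)^2P_t(z_1,z_3)P_t(z_2,z_4)\,d\nu(t).
\end{align*}
Since $\Psi_{34}\circ\iota=\Psi_{43}$, the second inner product is given by the same formula with $z_3$ and $z_4$ exchanged.

To compute $J_\infty$, take $g_w=[r]\sigma_0n(x)$. Then $w=(1/r,x/r)$ and $dw=|r|^{-3}dr\,dx$. Moreover,
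\[
\omega(g_w)\Psi_{ij}(1)=r^2\int_0^\infty y\,\psi(y)\,\mathcal B_{ij}(ry^{1/2})\,e(xy)\,dy,
\]
where
\[
\mathcal B_{ij}(r):=\int_{G(\R)}k(gz_j,z_i)\,e(r\tr g)\,dg .
\]
Parseval's identity in $x$, followed by a rescaling of $r$, gives
\[
J_\infty=\int_\R\mathcal B_{12}(r)\overline{\mathcal B_{34}(r)}\,|r|\,dr .
\]
The trace is invariant under conjugation. Averaging over conjugation by the stabilizer of $z_i$ replaces $k(gz_j,z_i)$ by $k_{ij}(gz_i,z_i)$, and a further conjugation replaces $z_i$ by $z$. View $k_{ij}$ as a function of $\rho\ge1$. Since $\tr g=2\rho\cos(\arg a)$, formula \eqref{eq:measure} gives the Bessel integral
\[
\mathcal B_{ij}(r)=8\pi^2\int_1^\infty k_{ij}(\rho)J_0(4\pi r\rho)\,\rho\,d\rho .
\]
By the Plancherel formula for the Hankel transform,
\begin{align*}
J_\infty&=8\pi^2\int_1^\infty k_{12}(\rho)k_{34}(\rho)\,\rho\,d\rho=\pi\int_\HH k_{12}(\cdot,z)k_{34}(\cdot,z)\,d\mu\\
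&=\pi\int_0^\infty h(t)^2P_t(z_1,z_2)P_t(z_3,z_4)\,d\nu(t).
\end{align*}
Inserting these evaluations into \eqref{eq:three} proves \eqref{eq:main}.

\section{Orthogonal pairs in a thin slab}\label{sec:count}
We now prove the proposition of \S\ref{sec:count-statement}. After rescaling $\bx$ by $N$ and renaming $N^2$ as $N$, we may assume that $f_\fin$ is supported on integral vectors and is periodic modulo $N$. The rescaling costs only a factor $N^C$.

Regard the sum
\begin{equation}\label{eq:sum}
\sum_{u,v\in\Z^3,\ u\cdot v=0}f_\fin(\bx)\,F(\bx'/X,\bx''/Y)
\end{equation}
as a function on $\bX_N$, by allowing $\sg_z$ in \eqref{eq:primes} to vary. By strong approximation, $\cD(f_0)$ is the value of this function at $\sg_z$ minus its mean. Throughout this section, the word ``mean'' refers to this average.

\subsection{Upper bounds}\label{sec:upper}
Put $\eta(X):=X^{1/3}+X^3$ and $\beta(X):=X^{1/3}+X^6$. A \emph{primitive pair} is a pair of primitive vectors $u,v\in\Z^3$ with $u\cdot v=0$.

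\begin{lemma*}
For all positive values of the parameters, the following bounds hold both at $\sg_z$ and in the mean.
\begin{enumerate}
\item The number of nonzero $u\in\Z^3$ with $|u'|\le X$ and $|u''|\le Y$ is $O(\eta(X)^2Y^2)$. The same holds for $v$.
\item The number of primitive pairs with $|u'|\le X_1$, $|u''|\le Y_1$, $|v'|\le X_2$ and $|v''|\le Y_2$ is $O(\beta(X_1)\beta(X_2)Y_1Y_2)$.
\end{enumerate}
\end{lemma*}
\begin{proof}
(1) Let $u\neq0$ satisfy $|u'|\le2X$. If $|u''|\ge|u'|$, then $|u''|\asymp|u|\gg X^{-1/3}$ by \eqref{eq:dioph2}. Otherwise $|u|\ll X$, and then $|u''|\gg X^{-3}$. Applying this to differences, we see that the points $u''$ with $|u'|\le X$, including the origin, are separated by $\gg1/\eta(X)$. This proves the bound at $\sg_z$. The mean is $O(XY^2)$ by Siegel's theorem.

(2) Fix a primitive $u$. The vectors $v$ orthogonal to it form a planar lattice of covolume $\asymp|u|$. Its plane meets the cylinder $|v'|\le X_2$, $|v''|\le Y_2$ in a symmetric convex set of area $O(X_2Y_2|u|/|u''|)$. This set contains $O(1+X_2Y_2/|u''|)$ primitive vectors. By (1), the sum of $1/|u''|$ over the relevant $u$ is $O(\eta(X_1)^2Y_1)$. So the count is
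\[
\ll\eta(X_1)^2(Y_1^2+X_2Y_1Y_2),
\]
and the same bound holds with the indices exchanged. The smaller of the two bounds is at most
\[
Y_1Y_2\big(\eta(X_1)\eta(X_2)+\eta(X_1)^2X_2+X_1\eta(X_2)^2\big)\ll\beta(X_1)\beta(X_2)Y_1Y_2 .
\]

The primitive pairs form the $\SL_3(\Z)$-orbit of $(e_1,e_3)$, whose stabilizer is the upper unipotent subgroup. By unfolding, the mean is a constant times the invariant volume of the region on the cone $u\cdot v=0$. That volume is $\ll\int X_2Y_2|u''|^{-1}du\ll X_1X_2Y_1Y_2$.
\end{proof}

A vector on the cone with $u,v\neq0$ is uniquely of the form $(l_1u_*,l_2v_*)$, where $l_1,l_2\ge1$ and $(u_*,v_*)$ is a primitive pair. For $L\ge1$, the number of nonzero $\bx$ on the cone with $|\bx'|\le LX$ and $|\bx''|\le LY$ is therefore
\begin{equation}\label{eq:multiples}
\ll L^2Y^2\Big(\eta(LX)^2+\sum_{l_1,l_2\ge1}\frac{\beta(LX/l_1)\beta(LX/l_2)}{l_1l_2}\Big)\ll L^{14}\beta(X)^2Y^2,
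\end{equation}
both at $\sg_z$ and in the mean. The term $\bx=0$ cancels in $\cD$. Summing over dyadic $L$ proves \eqref{eq:count-a}.

\subsection{Truncation}\label{sec:trunc}
For \eqref{eq:count-b}, we may absorb $X$ into $F$ and so assume that $X=1$. We may also assume that $Y$ is large and that $\|F\|_C\le1$.

Consider first the terms of \eqref{eq:sum} with $v=0$, and apply Poisson summation in $u$. By Siegel's theorem, the zero frequency equals the mean of these terms up to $O(1)$. The other frequencies are $\xi/N$ with $0\ne\xi\in\Z^3$, where $\xi$ transforms like $v$. By part (1) of the lemma, they contribute
\[
\ll Y^2\sum_{\xi\ne0}\Big(1+\frac{|\xi'|+Y|\xi''|}N\Big)^{-20}\ll N^8 .
\]
The terms with $u=0$ are treated in the same way.

Now suppose that $u,v\ne0$, and let $Z\le Y^{1/10}$ be a small power of $Y$. By \eqref{eq:multiples}, the terms with $\max(l_1,l_2)>Z$ contribute $O(Z^{-1/3}Y^2)$. By part (2) of the lemma, at a further cost $O(Y^2/Z)$ we may multiply $F$ by a smooth cutoff restricting to
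\[
|\bx'|\le Z,\qquad Y/Z\le|u''|,|v''|\le YZ .
\]
Both estimates also hold in the mean. For each remaining $(l_1,l_2)$, we absorb these factors into $F$ and $f_\fin$.

It now suffices to prove the following claim. \emph{Suppose that $F$ is supported where $|\bx'|\le Z$ and $Z^{-2}\le|u''|,|v''|\le Z$, and that its derivatives up to a sufficiently large fixed order are $O(Z^C)$. Then the part of \eqref{eq:sum} coming from primitive pairs differs from its mean by $O((NZ)^CY^{2-c})$.} Indeed, \eqref{eq:count-b} follows on summing over $l_1,l_2\le Z$ and taking $Z$ small enough.

\subsection{Proof of the claim}
Write $(u',u'')=(u_1,u_2,u_3)$ and $(v',v'')=(v_1,v_2,v_3)$. After a partition of unity in the direction of $u''$, and a rotation of the last two coordinates if necessary, we may assume that $|u_2|\le2|u_3|$ on the support of $F$. Let $(p,q)$ be the image of $\sg_z\bx$ under $\sa(Y)\sn(s)$:
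\[
p=\big(u_1,\ Y(u_2+su_3),\ u_3/Y\big),\qquad q=\big(v_1,\ v_2/Y,\ Y(v_3-sv_2)\big).
\]
Fix $\chi\in C_c^\infty((-1,1))$ with integral $1$. Since $p_2/p_3=Y^2(s+u_2/u_3)$, we have
\begin{equation}\label{eq:average}
F(\bx',\bx''/Y)=Y^2\int_{-3}^3F_s(p,q)\,ds,
\end{equation}
where
\[
F_s(p,q):=\chi\Big(\frac{p_2}{p_3}\Big)F\Big(p_1,q_1;\ \frac{p_2}{Y^2}-sp_3,\ p_3,\ q_2,\ \frac{q_3}{Y^2}+sq_2\Big).
\]

On the support of $F_s$, we have $p_1,p_2,p_3,q_1,q_2\ll Z$ and $|p_3|\gg Z^{-2}$. If $p\cdot q=0$, it follows that $q_3\ll Z^4$. We may therefore multiply $F_s$ by a smooth cutoff to $q_3\ll Z^4$ without changing it on the cone. The lower bound for $|v''|$ then forces $|q_2|\gg Z^{-2}$. Thus $F_s$ is supported where $|p|$ and $|q|$ lie between $Z^{-C}$ and $Z^C$, and its derivatives in $(s,p,q)$ of bounded order are $O(Z^C)$.

Define a function on $\bX_N$ by
\[
\cG_s(\sg):=\sum_{\bx\text{ a primitive pair}}f_\fin(\bx)F_s(\sg\bx).
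\]
Suppose that some $\sg\bx=(p,q)$ lies in the support of $F_s$. After multiplying $\sg$ on the right by an element of $\SL_3(\Z)$, we may assume that $\bx=(e_1,e_3)$ and that the unipotent Iwasawa component of $\sg$ is bounded. The diagonal component is then $\diag(|p|,|q|/|p|,1/|q|)$, so $\|\sg^{\pm1}\|\ll Z^C$. In particular, only $O(Z^C)$ pairs contribute. Hence $\cG_s$ and $\partial_s\cG_s$ have complexity $O(Z^C)$.

The identity \eqref{eq:average} holds with any $\sg$ in place of $\sg_z$. So the sum in the claim, as a function of $\sg\in\bX_N$, equals
\[
Y^2\int_{-3}^3\cG_s(\sa(Y)\sn(s)\sg)\,ds .
\]
Its mean is $Y^2\int_{-3}^3\int_{\bX_N}\cG_s\,ds$. We divide $[-3,3]$ into unit intervals and apply the lemma of \S\ref{sec:equi} to each. This proves the claim, and with it the proposition.

\section{The error term}\label{sec:error}
We now prove \eqref{eq:error}. Denote its left side by $\mathcal E$.

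\subsection{Unfolding}
Let $\widetilde f(w,\bx)$, for $w\in\A^2$ and $\bx\in W_3(\A)$, be the partial Fourier transform of $f$ in the variable $v_0$ alone. By \eqref{eq:poisson},
\begin{equation}\label{eq:wsum}
\theta(g;f)-\theta^\av(g;f)=\sum_{w\in\Q^2}\Xi\big(g;\widetilde f(wg,\cdot)\big).
\end{equation}
To remove the term $w=0$, we express the constant function as an incomplete Eisenstein series; compare \cite{NelsonEval}. The function
\[
\chi_0(w):=(1-2\pi|w_\infty|^2)\,e^{-\pi|w_\infty|^2}\,1_{\widehat\Z^2}(w_\fin)
\]
has $\chi_0(0)=1$ and is the negative of its symplectic Fourier transform. Thus $\sum_w\chi_0(wg)=0$ for all $g$. We may therefore replace $\widetilde f$ in \eqref{eq:wsum} by
\[
f^\flat(w,\bx):=\widetilde f(w,\bx)-\chi_0(w)\widetilde f(0,\bx),
\]
which vanishes at $w=0$.

Write each nonzero $w$ as $(0,r)\sigma$, with $r\in\Q^\times$ and $\sigma\in P(\Q)\backslash G(\Q)$. The bound for $\Xi$ in \S\ref{sec:mean} and Siegel's theorem show that the resulting sum is absolutely integrable. Put $K:=\SO(2)\times G(\widehat\Z)$. Unfolding the sum over $\sigma$ and applying \eqref{eq:constant-term}, we obtain
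\begin{equation}\label{eq:unfolded}
\mathcal E\ll\int_K\int_0^\infty\sum_{r\in\Q^\times}\Big|\cD\Big(\omega(a(y)g_0)f^\flat\big((0,r)a(y)g_0,\,\cdot\,\big)\Big)\Big|\,\frac{dy}{y^2}\,dg_0 .
\end{equation}
Here $\omega$ acts only in the variable $\bx$.

\subsection{The shape of the integrand}
The function $f^\flat$ is a sum of two products of a real and a finite component. We treat each product separately. Since $mR\subseteq\alpha^{-1}R\subseteq m^{-1}R$, the finite component has level $N\ll m$. By \S\ref{sec:weil}, the finite component of the argument of $\cD$ in \eqref{eq:unfolded} has level $N$ and is $O(N^C)$. It vanishes unless $r\in N^{-1}\Z$.

By the lemma of \S\ref{sec:ppi}, the real component is $T^4F(w,\bx',T\bx'')$, where each Schwartz seminorm of $F$ is $\ll U^{O(1)}$. The real Weil representation factors as $\omega'\otimes\omega''$, acting in $\bx'$ and $\bx''$ respectively. Since $\bx''$ has four coordinates,
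\[
T^4F(w,\bx',T\bx'')=T^2\,\omega''(a(T^2))F .
\]
Let the real component of $g_0$ be the rotation $g_\vartheta$ through the angle $\vartheta$. In the Iwasawa decomposition $g_\vartheta a(T^2)=n(x_\vartheta)a(S^{-2})g_{\vartheta'}$, we have
\[
S^2=T^2\sin^2\vartheta+T^{-2}\cos^2\vartheta,\qquad|x_\vartheta|\le|\cot\vartheta| .
\]
The function $F_\vartheta:=\omega'(g_\vartheta)\omega''(g_{\vartheta'})F$ again has seminorms $\ll U^{O(1)}$, because $\SO(2)$ acts equicontinuously on Schwartz space.

On the cone, $u''\cdot v''=-u'v'$. So the real component of the argument of $\cD$ agrees on the cone with
\[
y^{3/2}\,T^2S^{-2}\,F^\sharp(\bx'/X,\bx''/Y),\qquad X:=y^{-1/2},\quad Y:=Sy^{-1/2},
\]
where
\[
F^\sharp(\bx',\bx''):=e(-x_\vartheta u'v')\,F_\vartheta\big((0,ry^{-1/2})g_\vartheta,\bx',\bx''\big).
\]
For each fixed $j\ge0$,
\[
\|F^\sharp\|_j\ll U^{O_j(1)}|\sin\vartheta|^{-j}\,(1+|r|y^{-1/2})^{-20}.
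\]

\subsection{Conclusion}
The sum of $(1+|r|y^{-1/2})^{-20}$ over $0\ne r\in N^{-1}\Z$ is $O(N^{20}y^{1/2}\min(1,y^9))$. Also, $y^{3/2}S^{-2}Y^2=y^{1/2}$. By \eqref{eq:count-a}, any region $\Omega$ in the variables $(y,\vartheta)$ therefore contributes to \eqref{eq:unfolded} an amount
\[
\ll(mU)^CT^2\iint_\Omega\min(1,y^9)\,(y^{-1/3}+y^{-6})\,\frac{dy}y\,d\vartheta .
\]
Let $Z$ be a small power of $T$. The region where $y>Z$, $y<1/Z$ or $|\sin\vartheta|<1/Z$ contributes $O((mU)^CT^2Z^{-1/3})$. On its complement we have $Y\ge TZ^{-3/2}$, and \eqref{eq:count-b} bounds the contribution by $O((mUZ)^CT^{2-c})$. Taking $Z$ small enough proves \eqref{eq:error}.

\section{Removal of the weights}\label{sec:weights}
Finally, we deduce \eqref{eq:unweighted} from \eqref{eq:weighted}, by the method of Kowalski--Michel \cite{KM}. Abbreviate
\[
Q_\varphi:=L_\varphi V(t_\varphi/T)^2\prod_{i=1}^4\varphi(z_i).
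\]
We must evaluate $\sum_\varphi Q_\varphi/L_\varphi$. By \eqref{eq:weighted} with $\alpha=1$ and H\"older's inequality, $\sum_\varphi|Q_\varphi|\ll U^CT^2$.

\subsection{Twisted moments}
Let $(n,D)=1$. Then $n\lambda_\varphi(n^2)\varphi(z_1)$ is the sum of $\varphi(\alpha z_1)$ over the cosets $\Gamma\alpha$ of norm one elements whose denominator divides $n$. There are $m^2\prod_{p\mid m}(1+1/p)$ cosets of denominator $m$. Hence \eqref{eq:weighted} gives
\begin{equation}\label{eq:twisted}
\sum_\varphi\lambda_\varphi(n^2)Q_\varphi=\mathfrak m(n)I+O\big((nU)^CT^{2-c}\big),
\end{equation}
where $\mathfrak m(n):=n^{-1}\sum_{m\mid n}\prod_{p\mid m}(1+1/p)$.

Define coefficients $c_\varphi(n)$ by
\[
\frac1{L^D(s,\ad\varphi)}=\prod_{p\nmid D}\Big(1-\frac{\lambda_\varphi(p^2)}{p^s}+\frac{\lambda_\varphi(p^2)}{p^{2s}}-\frac1{p^{3s}}\Big)=\sum_{n\ge1}\frac{c_\varphi(n)}{n^s}.
\]
Each nonzero $c_\varphi(n)$ has the form $\pm\lambda_\varphi(n_0^2)$, where $n_0\mid n$ and the sign depend only on $n$. Let $\mathfrak c(n)$ be obtained by replacing $\lambda_\varphi(n_0^2)$ by $\mathfrak m(n_0)$. Since $\mathfrak m(p)=2/p+1/p^2$, the series $\sum\mathfrak c(n)n^{-s}$ converges absolutely for $\Re s>1/3$, and
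\[
\sum_n\frac{\mathfrak c(n)}n=\prod_{p\nmid D}\Big(1-\frac2{p^2}+\frac1{p^4}\Big)=\zeta^D(2)^{-2}.
\]
Let $Z$ be a small power of $T$, and put $R_\varphi:=\zeta^D(2)^2\sum_nc_\varphi(n)n^{-1}e^{-n/Z}$. By \eqref{eq:twisted},
\begin{equation}\label{eq:mollified}
\sum_\varphi R_\varphi Q_\varphi=I+O\big(T^2Z^{-1/2}+(ZU)^CT^{2-c}\big).
\end{equation}

\subsection{Approximation of $1/L_\varphi$}
The newforms attached to $\cF$ have squarefree level and trivial character, and no nontrivial quadratic twist of such a form has squarefree level. Their adjoint lifts are therefore cuspidal \cite{GJ} and pairwise distinct \cite{Ramakrishnan}. For $\varphi\in\cF(2T)$, these lifts have analytic conductor $O(T^2)$.

We use the density theorem of Thorner--Zaman \cite{TZ}: the $L$-functions of the cuspidal representations of $\mathrm{PGL}_3$ over $\Q$ of analytic conductor at most $H$ have, in total, $O(H^{C(1-\sigma)})$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le H$. Hence there is an absolute $c_0>0$ such that, for all but $O(T^{1/4})$ forms $\varphi\in\cF(2T)$, the function $L(s,\ad\varphi)$ has no zero with $\Re s\ge1-2c_0$ and $|\Im s|\le T$.

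For each unexceptional form, the Borel--Carath\'eodory and three-circles theorems give $1/L^D(s,\ad\varphi)\ll T^\eps$ for $\Re s\ge1-c_0$ and $|\Im s|\le T/2$. We shift the contour in
\[
R_\varphi=\frac1{2\pi i}\int_{(2)}\frac{\zeta^D(2)^2}{L^D(1+s,\ad\varphi)}\,\Gamma(s)Z^s\,ds
\]
and obtain $R_\varphi=1/L_\varphi+O(T^\eps Z^{-c_0})$.

For the exceptional forms, we use the trivial bound $R_\varphi\ll Z^C$, the standard estimate $L_\varphi\ll T^\eps$, and the bound $\varphi(z_i)\ll T^{5/12+\eps}$ of \cite{IS}. Altogether,
\[
\sum_\varphi\Big|\frac1{L_\varphi}-R_\varphi\Big|\,|Q_\varphi|\ll U^CT^{2+\eps}Z^{-c_0}+Z^CT^{23/12+\eps}.
\]
Combining this with \eqref{eq:mollified}, and taking $Z$ to be a sufficiently small absolute power of $T$, proves \eqref{eq:unweighted}. The proof of Theorem \ref{thm:wick} is complete.

\end{document}
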